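# The full mapping locus of a minimal CR manifold is semianalytic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a minimal generic real-analytic submanifold and $M'$ an arbitrary real-analytic set. We prove that the images of a point $p\in M$ under all nonconstant holomorphic maps $(M,p)\to M'$ form a semianalytic set. Della Sala, Lamel and Reiter proved this for maps that are finitely nondegenerate of a fixed order. The proof rests on two further theorems for arbitrary real-analytic targets: uniform strong Artin approximation, and uniform finite jet determination.

## 1. Results

Throughout, $M\subset\mathbb C^N$ is a generic real-analytic submanifold that is minimal at every point. The target is
$$M'=\{w\in\Omega:\rho(w,\bar w)=0\},$$
where $\rho=(\rho_i)$ is any finite tuple of real-valued real-analytic functions on an open set $\Omega\subset\mathbb C^{N'}$. Our statements are local and minimality is an open condition, so this covers all minimal germs and all real-analytic targets.

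A *map* $H:(M,p)\to M'$ is a holomorphic germ at $p$ sending $M$ into $M'$. The *mapping locus* is
$$E(p)=\{H(p): H:(M,p)\to M'\text{ nonconstant}\}.$$
A map is *$\ell$-finitely nondegenerate* if the vectors $\bar L_1\cdots\bar L_j\,\varrho_w(H,\bar H)(p)$ span $\mathbb C^{N'}$. Here $j\le\ell$, the $\bar L_i$ are CR vector fields on $M$, and $\varrho$ ranges over the ideal of $M'$ at $H(p)$. Let $E_\ell(p)$ be the locus of these maps. Let $\Sigma$ be the set of points of $M'$ lying on a germ of a complex curve contained in $M'$.

### Previously known results

* **Mapping loci.** Della Sala, Lamel and Reiter [DLR, Theorem 1] proved that each $E_\ell(p)$ is semianalytic, following the equidimensional work [DJL]. Minimality is a hypothesis of the parametrization theorem behind their proof. That proof does not apply to $E(p)$ or to $\bigcup_\ell E_\ell(p)$. Adamus, Randriambololona and Shafikov [ARS, Theorem 1.1] proved that $\Sigma$ is closed and semianalytic, and we use this.
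* **Approximation.** Formal maps can be approximated by holomorphic ones when the target is real-algebraic [MMZ] or partially algebraic [Mir]. Formal maps with $H(p)\notin\Sigma$ converge [LM1]. For arbitrary analytic targets, smooth CR maps can be approximated at generic points [Su].
* **Finite jet determination.** In positive codimension and without nondegeneracy assumptions, this is known for spheres [MZ], for classes of Nash manifolds [LM2], and for Nash sets when the maps do not send $M$ into $\Sigma$ [LMR].

### New results

Call a set of jets $(p,j_p^kH)$ *finitely described* if, locally in $(p,H(p))\in M\times\Omega$, it is a finite Boolean combination of equations and inequalities that are real-analytic in $(p,H(p))$ and polynomial in the real and imaginary parts of the derivatives. By Łojasiewicz's form of the Tarski–Seidenberg theorem [BM, Theorem 2.2], this class is stable under projections that forget derivatives. In particular, such sets project to semianalytic subsets of $M\times\Omega$.

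Below, $K\subset M$ and $K'\subset\Omega$ are arbitrary compact sets.

**Theorem 1.**

(a) *The set $\{(p,q):q\in E(p)\}$ is semianalytic in $M\times\Omega$. In particular, every $E(p)$ is semianalytic.*

(b) *For every $k$, the set of $k$-jets of all maps $(M,p)\to M'$, $p\in M$, is finitely described.*

(c) *Suppose $M'$ is coherent, for example a submanifold. There is $\ell_0$ such that every finitely nondegenerate map with $p\in K$ and $H(p)\in K'$ is $\ell_0$-finitely nondegenerate. Thus the loci $E_\ell(p)$ stabilize locally, and their union is semianalytic.*

Part (b) gives semianalyticity of the locus of any class of maps defined by a finitely described jet condition, such as immersions.

**Theorem 2 (uniform strong approximation).** *For every $k$ there is $\ell\ge k$ with the following property. Let $p\in K$, and let $\hat H$ be a formal holomorphic map at $p$ with $\hat H(p)\in K'$. If $\rho(\hat H,\overline{\hat H})|_M$ vanishes to order greater than $\ell$ at $p$, then there is a map $H:(M,p)\to M'$ with $j^k_pH=j^k_p\hat H$.*

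In particular, every formal map sending $M$ into $M'$ agrees to any prescribed order with a holomorphic one.

**Theorem 3 (finite jet determination).** *There is $k$ with the following property. Let $p\in K$, and let $H,G:(M,p)\to M'$ be maps with $H(p)\in K'$, neither of which sends $(M,p)$ into $\Sigma$. If $j^k_pH=j^k_pG$, then $H=G$.*

To my knowledge all three theorems are new. Theorem 2 removes the algebraicity hypothesis of [MMZ]. Theorem 3 removes the Nash hypothesis of [LMR] for holomorphic germs; merely smooth CR maps, which [LMR] also treats, are not considered here.

By compactness we may work locally. We let $p$ range over a small piece of $M$, and $H(p)$ over a polydisc $D$ centred at $0$. We assume that $\rho(w,\omega)$ is holomorphic near the closure of $D\times D$.

## 2. Tame germs

*Definable* means globally subanalytic, that is, definable in the o-minimal structure $\mathbb R_{\rm an}$. We use the following standard facts [DM].

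* Definability is preserved by first-order constructions.
* The finite sets in a definable family have bounded cardinality.
* Definable sets and maps admit $C^k$ cell decompositions for every $k$.

A set of holomorphic germs at $0\in\mathbb C^m$ is *tame* if the germs have representatives whose graphs belong to a single definable family. No lower bound on the size of their domains is required.

Polynomials of bounded degree form a tame set. So do the germs $\rho(q+W,\bar q+V)$, $q\in D$. Sums, products, reciprocals of units, derivatives, conjugation of coefficients, composition, local inverses and implicit functions all preserve tameness. Indeed, each operation is first-order once the radii of the relevant polydiscs are added to the parameters.

**Lemma 4.** *The nonzero germs in a tame set have bounded order of vanishing.*

*Proof.* Let $f$ have order $\mu\ge1$, and choose $\xi$ so that $\tau\mapsto f(\tau\xi)$ has order $\mu$. For suitable small $\varepsilon$ and $c\neq0$, the set $\{|\tau|<\varepsilon:f(\tau\xi)=c\}$ has exactly $\mu$ points. These sets belong to one definable family. ∎

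To obtain uniform bounds we use ultraproducts, following [BDLD]. Fix a nonprincipal ultrafilter on $\mathbb N$. "For most $\nu$" means for all $\nu$ in some member of it. The ultrapower $\mathbf C$ of $\mathbb C$ is an algebraically closed field with a conjugation.

A sequence $f_\nu\in\mathbb C[[x]]$ defines, coefficient by coefficient, a series $[f_\nu]\in\mathbf C[[x]]$. This operation respects sums, products, derivatives, conjugation and composition. Every element of $\mathbf C[[x]]$ arises from a sequence of polynomials.

Call a series *tame* if it equals $[f_\nu]$ for a tame set $\{f_\nu\}$. The tame series form a ring $\mathbf C\langle x\rangle$. Lemma 4 gives an identity principle:
$$\{f_\nu\}\text{ tame and }[f_\nu]=0\quad\Longrightarrow\quad f_\nu=0\text{ for most }\nu.\tag{1}$$

Let $h$ be a tuple in $\mathbf C[[x]]$ without constant term. A *model* of $h$ is a tame tuple $\tilde h$ without constant term such that
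$$P(x,h(x))=0\ \Longrightarrow\ P(x,\tilde h(x))=0\qquad\text{for all }P\in\mathbf C\langle x,y\rangle .$$

**Lemma 5.** *Every such $h$ is an $(x)$-adic limit of its models.*

*Proof.* We use a theorem of Denef and Lipshitz [DL, Theorem 1.1 and Remark 1.3]; see also [BCR, §2]. Let $\mathbf k$ be a field of characteristic zero. Consider rings $\mathbf k[x]\subset\mathcal W_x\subset\mathbf k[[x]]$, one for each finite tuple of variables. Suppose that $\mathcal W_{x,y}\cap\mathbf k[[x]]=\mathcal W_x$, and that the rings are stable under permutation of variables, inversion of formal units and Weierstrass division. Then each $\mathcal W_x$ is Noetherian, and every formal solution of a polynomial system over $\mathcal W_x$ is a limit of solutions in $\mathcal W_x$.

For the rings $\mathbf C\langle x\rangle$, only division needs checking (compare [PS]). Write $x=(x',x_m)$. Let $f=[f_\nu]$ and $g=[g_\nu]$ be tame, with $f$ regular of order $\mu$ in $x_m$. For most $\nu$, the germ $f_\nu$ is regular of order $\mu$, and ordinary division gives $g_\nu=q_\nu f_\nu+r_\nu$.

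On a suitable polydisc $\Delta'\times\Delta$, the remainder $r_\nu(x',\cdot)$ is the unique polynomial $r$ of degree less than $\mu$ such that
$$|g_\nu(x',\cdot)-r|\le C|f_\nu(x',\cdot)|\quad\text{on }\Delta,\text{ for some }C.$$
This description is first-order, so $\{r_\nu\}$ is tame. So is $\{q_\nu\}$, since $q_\nu$ is the continuous extension of $(g_\nu-r_\nu)/f_\nu$.

Now let $P_1,\dots,P_a$ generate the ideal of tame relations of $h$. Write
$$P_i(x,y)=\sum_j(y_j-h_j(x))\,g_{ij}(x,y)$$
with formal $g_{ij}$. This is a polynomial system over $\mathbf C\langle x,y\rangle$ in the unknowns $h_j,g_{ij}$. For any $c\ge2$ it has a tame solution $(h',g')$ with $h'(x,y)\equiv h(x)$ modulo $(x,y)^c$. Solving $y=h'(x,y)$ by the implicit function theorem gives a model $y=\tilde h(x)$ congruent to $h$ modulo $(x)^c$. ∎

## 3. Segre chains

Let $M$ have CR dimension $n$ and codimension $d$. Choose suitable linear coordinates $z=(z^\flat,z^\sharp)\in\mathbb C^n\times\mathbb C^d$. Near the origin, the complexification $\mathcal M$ of the translate $M-p$ has two parametrizations
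$$(\zeta,t)\mapsto(\gamma(\zeta,t),\zeta),\qquad (z,t)\mapsto(z,\bar\gamma(z,t)),\qquad t\in\mathbb C^n.$$
Here $\gamma(0,0)=0$, $\gamma(\zeta,t)^\flat=t$, and $\zeta^\sharp\mapsto\gamma(\zeta,t)^\sharp$ is locally biholomorphic. The map $\gamma=\gamma_p$ is holomorphic on a fixed polydisc, and is real-analytic and definable jointly with $p$. The manifold $\mathcal M$ is invariant under $(z,\zeta)\mapsto(\bar\zeta,\bar z)$.

Put $t_0=0$, $v^0=0$, and
$$v^{j+1}(t_1,\dots,t_{j+1})=\begin{cases}\bar\gamma(v^j,t_{j+1}),&j\text{ even},\\ \gamma(v^j,t_{j+1}),&j\text{ odd}.\end{cases}$$
These steps are reversible. For even $j$ we have $v^j=\gamma(v^{j+1},t_j)$, and for odd $j$ the same holds with $\bar\gamma$.

The minimality criterion of Baouendi, Ebenfelt and Rothschild [BER] says that $v^s$ has generic rank $N$ for $s=d+1$. Set
$$x=(t_1,\dots,t_{2s}),\qquad v=v^{2s},\qquad L=\{x:t_{s+i}=t_{s-i},\ 1\le i\le s\}.$$
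We need the following standard consequence:
$$v|_L=0,\text{ and }v\text{ is a submersion at points of }L\text{ arbitrarily near }0.\tag{2}$$
The first assertion follows from reversibility. For the second, take a point of $L$ at which $v^s$ has rank $N$. There $(v^s)^\sharp$ has rank $d$ in $t_1,\dots,t_{s-1}$. For fixed $t_s,\dots,t_{2s}$, the component $v^\sharp$ is a locally biholomorphic function of $(v^s)^\sharp$. Since $v^\flat=t_{2s}$, the rank of $v$ is $N$.

## 4. Approximation

Fix a sequence of source points $p_\nu$. In this section $\gamma=[\gamma_{p_\nu}]$, and $v^j=[v^j_\nu]$ are the corresponding tame Segre maps.

A *relation* is a triple $(F,f,g)$, where $F$ is tame, $f(z)$ and $g(\zeta)$ are formal tuples over $\mathbf C$ without constant terms, and
$$F(z,\zeta,f(z),g(\zeta))=0\quad\text{on }\mathcal M.$$
Vanishing on $\mathcal M$ is tested in either parametrization.

Using Artin's theorem along Segre chains is an established technique; see [MMZ, LM1]. For $d=0$, non-uniform approximation is Milman's theorem [Mil]. The point of the next lemma is to carry all relations and all models through the induction at once.

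**Lemma 6.** *Let $(F,f,g)$ be a relation.*

* *If $j$ is even and $h$ is a model of $f\circ v^j$, then $F(v^j,v^{j+1},h,g\circ v^{j+1})=0$.*
* *If $j$ is odd and $h$ is a model of $g\circ v^j$, then $F(v^{j+1},v^j,f\circ v^{j+1},h)=0$.*

*Proof.* For $j=0$ we have $h=0=f\circ v^0$, and the assertion is immediate. Suppose it holds at $j$ for every relation. We treat even $j$. The odd case follows by interchanging $(z,f,\gamma)$ and $(\zeta,g,\bar\gamma)$.

Define
$$G(\zeta,t,\eta)=F\bigl(\gamma(\zeta,t),\zeta,f(\gamma(\zeta,t)),\eta\bigr).$$
For a multi-index $\alpha$, let $f^{[\alpha]}=(\partial^\beta f-\partial^\beta f(0))_{|\beta|\le|\alpha|}$. By the chain rule, and because $t=z^\flat$, there is a tame series $F_\alpha$ with
$$\partial_t^\alpha G(\zeta,t,\eta)=F_\alpha(z,\zeta,f^{[\alpha]}(z),\eta)\big|_{z=\gamma(\zeta,t)}.$$
Since $G(\zeta,t,g(\zeta))=0$, the triple $(F_\alpha,f^{[\alpha]},g)$ is a relation.

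Let $h$ be a model of $g\circ v^{j+1}$, and let $\lambda$ be any model of $f^{[\alpha]}\circ v^j$. By the induction hypothesis, the tame series $F_\alpha(v^j,v^{j+1},\lambda,\eta)$ vanishes at $\eta=g\circ v^{j+1}$. By the definition of a model, it also vanishes at $\eta=h$.

Keep $h$ fixed and let $\lambda$ tend to $f^{[\alpha]}\circ v^j$, using Lemma 5. As $v^j=\gamma(v^{j+1},t_j)$, we obtain
$$(\partial_t^\alpha G)(v^{j+1},t_j,h)=0\qquad\text{for every }\alpha.$$
Taylor expansion in powers of $t_{j+2}-t_j$ gives $G(v^{j+1},t_{j+2},h)=0$. This is the assertion at $j+1$. ∎

**Proposition 7.** *Let $f(z)$ be a formal tuple over $\mathbf C$ without constant term, and let $k\ge0$. There is a tame $\tilde f\equiv f$ modulo $(z)^{k+1}$ such that:*

1. *whenever $(F,f,g)$ is a relation, so is $(F,\tilde f,g)$;*
2. *if $R$ is tame and $R(f(z),\bar f(\zeta))=0$ on $\mathcal M$, then $R(\tilde f(z),\bar{\tilde f}(\zeta))=0$ on $\mathcal M$.*

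*Proof.* Write $f=P+\sum_{|\beta|=k+1}z^\beta f_\beta$, where $P=[P_\nu]$ is the Taylor polynomial of degree $k+1$ and $f_\beta(0)=0$. Choose $P_\nu$ of degree at most $k+1$ with $P_\nu(0)=0$.

Take a model $(h,(h_\beta))$ of $(f\circ v,(f_\beta\circ v))$. Then $h$ is a model of $f\circ v$, and $h=P(v)+\sum v^\beta h_\beta$. Choose representatives $h_{\beta,\nu}$ from one definable family. Let $\Delta_\nu$ be a polydisc about $0$ on which they and $v_\nu$ are holomorphic, and put
$$h_\nu=P_\nu(v_\nu)+\sum_\beta v_\nu^\beta h_{\beta,\nu}.$$
Both $v_\nu$ and $h_\nu$ vanish on $L\cap\Delta_\nu$.

By (2), there is $a_\nu\in L\cap\Delta_\nu$ at which $v_\nu$ is a submersion. Inverting $v_\nu$ on a suitable affine $N$-plane through $a_\nu$ gives a local right inverse $\sigma_\nu$ with $\sigma_\nu(0)=a_\nu$. The germs $h_\nu\circ\sigma_\nu$ form a tame set, the point and the plane being additional parameters. Set $\tilde f=[h_\nu\circ\sigma_\nu]$. Then $\tilde f\equiv P\equiv f$ modulo $(z)^{k+1}$.

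Let $(F,f,g)$ be a relation, with $F=[F_\nu]$ and $\{F_\nu\}$ tame. Fix $m$. Represent the Taylor polynomial $g^m$ of $g$ of degree $m$ by polynomials $g^m_\nu$ of degree at most $m$ without constant term. Define
$$\Phi_\nu(x,t)=F_\nu\bigl(v_\nu(x),\zeta,h_\nu(x),g_\nu^m(\zeta)\bigr),\qquad \zeta=\bar\gamma_{p_\nu}(v_\nu(x),t).$$
All arguments of $F_\nu$ vanish on $(L\cap\Delta_\nu)\times\{0\}$. So $\Phi_\nu$ is holomorphic near this entire connected set.

By Lemma 6 with $j=2s$, replacing $g^m$ by $g$ in $[\Phi_\nu]$ gives zero. Hence $[\Phi_\nu]$ lies in the $(m+1)$-st power of the ideal of $L\times\{0\}$. Apply (1) to the finitely many derivatives of $\Phi_\nu$ of order at most $m$, restricted to $L\times\{0\}$. For most $\nu$ these restrictions vanish near the origin. By the identity theorem they also vanish at $(a_\nu,0)$.

Substituting $x=\sigma_\nu(z)$ now yields
$$F(z,\zeta,\tilde f(z),g^m(\zeta))\big|_{\zeta=\bar\gamma(z,t)}\in(z,t)^{m+1}.$$
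Since $m$ is arbitrary, part 1 follows.

For part 2, part 1 gives $R(\tilde f(z),\bar f(\zeta))=0$ on $\mathcal M$. By the symmetry of $\mathcal M$, also $\bar R(\bar{\tilde f}(\zeta),f(z))=0$ on $\mathcal M$. Apply part 1 to this relation and conjugate again. ∎

**Proof of Theorem 2.** Suppose that for some $k$ no $\ell$ works. Choose a counterexample $(p_\nu,\hat H_\nu)$ for $\ell=k+\nu$. Put
$$q_\nu=\hat H_\nu(p_\nu),\qquad f=[\hat H_\nu(p_\nu+z)-q_\nu],\qquad R=[\rho(q_\nu+W,\bar q_\nu+V)].$$
Then $R$ is tame, and $R(f(z),\bar f(\zeta))=0$ on $\mathcal M$.

Proposition 7 gives a tame solution $[\tilde f_\nu]$ with the same $k$-jet as $f$. By (1), for most $\nu$ the holomorphic germ $q_\nu+\tilde f_\nu(z-p_\nu)$ sends $M$ into $M'$. For most $\nu$ it also has the same $k$-jet as $\hat H_\nu$, a contradiction. ∎

## 5. A uniform test for complex curves

The next lemma is a uniform counterpart of D'Angelo's characterization of points of infinite type (see [ARS]). The integer $r$ stays fixed even as $q$ approaches $\Sigma$.

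**Lemma 8.** *There is $r\ge2$ with the following property. Let $q\in M'\cap D$, and let $I\subset\mathbb C\{W\}$ be an ideal of infinite codimension. If*
$$\rho_i(q+W,\bar q+V)\in\bigl(I(W),\bar I(V)\bigr)+(W,V)^r\quad\text{for all }i,\tag{3}$$
*then $q\in\Sigma$.*

*Proof.* Otherwise choose counterexamples $(q_\nu,I_\nu)$ with $r=\nu+2$. Put $R=[\rho(q_\nu+W,\bar q_\nu+V)]$, and consider the ideal
$$\mathbf I=\{[a_\nu]:a_\nu\in I_\nu\}\subset\mathbf C[[W]].$$
If $(W)^k\subset\mathbf I$, then $(W)^k\subset I_\nu+(W)^{k+1}$ for most $\nu$. Nakayama's lemma would give $(W)^k\subset I_\nu$, which is false. Thus $\mathbf C[[W]]/\mathbf I$ has positive dimension. Normalizing a one-dimensional quotient domain gives a nonzero formal curve $c(\tau)$ over $\mathbf C$, with $c(0)=0$, on which $\mathbf I$ vanishes.

Fix $k$. For $\nu\ge k$, condition (3) expresses each $\rho_i(q_\nu+W,\bar q_\nu+V)$, modulo $(W,V)^k$, as
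$$\sum_{|\beta|<k}\bigl(a_{\beta,\nu}(W)V^\beta+W^\beta\,\bar b_{\beta,\nu}(V)\bigr),\qquad a_{\beta,\nu},b_{\beta,\nu}\in I_\nu.$$
The number of terms is independent of $\nu$. Hence $R_i\in(\mathbf I(W),\bar{\mathbf I}(V))+(W,V)^k$ for every $k$, and so $R(c(\tau),\bar c(\tau'))=0$.

Apply Proposition 7 with source $M=\mathbb C$, for which $d=0$ and $\mathcal M=\mathbb C^2$. We obtain a nonzero tame curve $[c_\nu]$ satisfying the same equation. By (1), for most $\nu$ the germ $q_\nu+c_\nu$ is a nonconstant holomorphic curve in $M'$ through $q_\nu$. This contradicts $q_\nu\notin\Sigma$. ∎

## 6. Tameness of the maps

We now work over $\mathbb C$, and translate each source point $p$ to $0$.

**Proposition 9.** *Consider all maps $H:(M-p,0)\to M'$ with $H(0)\in D$ that satisfy at least one of the following conditions:*

(i) *$H$ does not send the germ $(M-p,0)$ into $\Sigma$;*

(ii) *the vectors $\partial_t^\alpha\rho_{i,w}\bigl(H(0),\bar H(\bar\gamma(0,t))\bigr)\big|_{t=0}$, over all $i$ and $\alpha$, span $\mathbb C^{N'}$.*

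*These maps form a tame set, with $p$ allowed to vary.*

The idea of adjoining a meromorphic unknown and reflecting twice comes from the treatment of spheres in [MZ]. Here Lemma 8 takes the place of positivity of the Hermitian form, and definability takes the place of rational formulas.

*Proof.* A *finite correspondence* means a definable set-valued map with finite values. All such correspondences below are independent of $H$. "Almost every" refers to Lebesgue measure on a neighbourhood of the origin, which may depend on $H$.

**Step 1: an auxiliary unknown.** Take $r$ from Lemma 8. Let $\mathcal P$ be the space of polynomials in $N'$ variables of degree less than $r$, and let $b=\dim\mathcal P$. Write $\mathrm T_W$ for Taylor truncation to $\mathcal P$ in the variable $W$.

On a small polydisc $U\times U'$ in $(z,t)$, put
$$R_i(z,t,w)=\rho_i\bigl(w,\bar H(\bar\gamma(z,t))\bigr),\qquad e_i(z,t)=\mathrm T_WR_i(z,t,H(z)+W).$$
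The mapping equation says that $R_i(z,t,H(z))=0$. Define
$$A(z)=\operatorname{span}\{e_i(z,t):t\in U',\text{ all }i\}\subset\mathcal P.$$

For any fixed $t$, this is also the span of all $\partial_t^\alpha e_i(z,t)$. Over the field of meromorphic functions, the spans of the derivatives of order at most $j$ increase strictly with $j$ until they stabilize. Hence, off a proper analytic subset of $U\times U'$,
$$A(z)=\operatorname{span}\{\partial_t^\alpha e_i(z,t):|\alpha|\le b,\text{ all }i\}.\tag{4}$$

At a point where $\dim A(z)$ is maximal, choose a basis among the $e_i(z,t)$ and a coordinate subspace of $\mathcal P$ complementary to $A(z)$. Off a proper analytic subset of $U$, let $\pi(z)$ be the projection onto this subspace with kernel $A(z)$. By Cramer's rule, $\pi$ is meromorphic on $U$. Set $u=(H,\pi)$.

**Step 2: a system with an isolated solution.** Restrict $(z,t)$ to a smaller polydisc and write $\zeta=\bar\gamma(z,t)$. Consider the following equations for $w\in D$, for all $i$:
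$$\partial_t^\alpha R_i(z,t,w)=0\quad(|\alpha|\le b),\qquad\quad \bar\pi(\zeta)\,\mathrm T_V\rho_i(w,\bar H(\zeta)+V)=0.\tag{5}$$
The point $w=H(z)$ solves the first group. It solves the second because $(\bar\zeta,\bar z)\in\mathcal M$, so the conjugate of $\mathrm T_V\rho_i(H(z),\bar H(\zeta)+V)$ is $e_i(\bar\zeta,\bar z^\flat)\in A(\bar\zeta)$.

Let $I_{z,t}\subset\mathbb C\{W\}$ be generated by the components of the left sides of (5), with $w=H(z)+W$. We discard the proper analytic set where (4) fails or where $\pi(z)$ or $\bar\pi(\zeta)$ has not been defined. At the remaining points,
$$A(z)\subset I_{z,t}+(W)^r.\tag{6}$$

We claim that $I_{z,t}$ has finite codimension at one of these points.

In case (ii), for $z$ near $0$ the linear parts of the elements of $A(z)$ span all linear forms. Since $r\ge2$, (6) gives $I_{z,t}=(W)$.

In case (i), closedness of $\Sigma$ gives a nonempty open set of small $z\in M-p$ with $q=H(z)\notin\Sigma$. The points $(z,\bar z^\flat)$, $z\in M-p$, form a maximally totally real submanifold. So we can choose such a $z$ with $(z,t)=(z,\bar z^\flat)$ outside the discarded set. Then $\zeta=\bar z$. Split
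$$\mathrm T_V\rho_i(q+W,\bar q+V)=\bar\pi(\bar z)\mathrm T_V\rho_i+(1-\bar\pi(\bar z))\mathrm T_V\rho_i.$$
As a polynomial in $V$, the first term has coefficients in $I_{z,t}$. The second term belongs to $\mathbb C\{W\}\otimes\overline{A(z)}$. By (6), condition (3) holds for $I_{z,t}$. Since $q\notin\Sigma$, Lemma 8 proves the claim.

At the point just found, for some integer $c$,
$$\dim\mathbb C\{W\}/(I_{z,t}+(W)^c)<c.$$
This is a lower bound on the rank of a matrix that is meromorphic in $(z,t)$ and holomorphic at that point. It therefore holds off a proper analytic set. Wherever it holds, $I_{z,t}+(W)^j=I_{z,t}+(W)^{j+1}$ for some $j<c$, so $(W)^j\subset I_{z,t}$ by Nakayama's lemma. Thus $H(z)$ is an isolated solution of (5) for almost every $(z,t)$.

The system (5) depends definably on $(p,z,\zeta,j^b\bar u(\zeta))$. Its isolated solutions in $D$ form a discrete definable set, which is finite. Given these data and $H(z)$, formula (4) determines $A(z)$ definably, and $\pi(z)$ is then one of finitely many coordinate projections. Hence there is a finite correspondence $\Psi_0$ with
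$$u(z)\in\Psi_0\bigl(p,z,\zeta,j^b\bar u(\zeta)\bigr)\quad\text{for almost every }(z,\zeta)\in\mathcal M.$$

**Step 3: differentiation.** Fix $k$. By cell decomposition, $\Psi_0$ is a finite union of graphs of maps $\psi$, each the restriction of a definable $C^k$ map on an open set.

Away from the poles, the subset of $\mathcal M$ on which $u(z)=\psi(p,z,\zeta,j^b\bar u(\zeta))$ is locally subanalytic, so its boundary has measure zero. Therefore almost every point has a neighbourhood on which this identity holds for one fixed $\psi$.

Differentiate the identity in $z$, with $\zeta=\bar\gamma(z,t)$ and $t$ fixed. The chain rule gives a finite correspondence $\Psi_k$ with
$$j^ku(z)\in\Psi_k\bigl(p,z,\zeta,j^{k+b}\bar u(\zeta)\bigr)\quad\text{almost everywhere on }\mathcal M.\tag{7}$$
Conjugation gives the analogous inclusion for $j^k\bar u(\zeta)$ in terms of $j^{k+b}u(z)$.

**Step 4: iteration.** Start the chains of Section 3 at a variable point $v^0=z_0$, and write $v(z_0;x)$ for their endpoint. Each consecutive pair of points of the chain depends submersively on $(z_0,x)$, as a point of $\mathcal M$. The exceptional sets in (7) therefore pull back to null sets.

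Applying (7) and its conjugate alternately, $2s$ times in all, gives a finite correspondence $\Psi$ with
$$H(v(z_0;x))\in\Psi\bigl(p,z_0,j^{2sb}u(z_0),x\bigr)\tag{8}$$
for almost every $(z_0,x)$ in a small polydisc.

By (2), choose $(0,a)$ in this polydisc such that $v(0;a)=0$ and $v(0;\cdot)$ is a submersion at $a$. For every sufficiently small $z_0$ there is $a'$ near $a$ with the same two properties for $v(z_0;\cdot)$. By Fubini's theorem, we can fix such a $z_0$ for which (8) holds for almost every $x$ in a small polydisc $B$ about $a'$.

**Step 5: choosing the branch.** Treat $p$, $z_0$, $j^{2sb}u(z_0)$ and the centre and radius of $B$ as parameters. Take one cell decomposition of the resulting definable family of correspondences on $B$.

For our parameter values, the open cells of $B$ are connected and have dense union. Over each of them, the correspondence is a finite disjoint union of graphs of continuous maps. By (8) and continuity, $H\circ v(z_0;\cdot)$ coincides on the cell with one of these maps.

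Its graph over $B$ is therefore the relative closure of a union of fibres of cells. There are only finitely many choices of cells, so these graphs belong to a single definable family. Finally, compose with a right inverse of $v(z_0;\cdot)$ sending $0$ to $a'$, obtained by inversion on an affine $N$-plane. This recovers the germ $H$ and proves tameness. ∎

## 7. Proofs of Theorems 3 and 1

**Proof of Theorem 3.** By Proposition 9, the components of all the differences $H(p+z)-G(p+z)$ form a tame set. Take $k$ to be the bound on their orders given by Lemma 4. ∎

**Proof of Theorem 1(b).** Given $k$, take $\ell$ from Theorem 2. The condition that $\rho(\hat H,\overline{\hat H})|_M$ vanish to order greater than $\ell$ at $p$ consists of finitely many equations. By the chain rule, they are real-analytic in $(p,\hat H(p))$ and polynomial in the derivatives of orders $1,\dots,\ell$ and their conjugates. They therefore define a finitely described set of $\ell$-jets. By Theorem 2, its projection to $k$-jets is exactly the set of $k$-jets of maps. ∎

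**Proof of Theorem 1(a).** Take $k$ from Theorem 3.

If $q\in\Sigma$, there is a nonconstant holomorphic curve $c:(\mathbb C,0)\to(M',q)$. The map $z\mapsto c(z_1-p_1)$ shows that $q\in E(p)$ for every $p$.

If $q\notin\Sigma$, compare any map satisfying $H(p)=q$ with the constant map $q$. By Theorem 3, $H$ is nonconstant exactly when its $k$-jet is nonconstant.

Locally, $\{(p,q):q\in E(p)\}$ is therefore the union of $M\times\Sigma$ and the projection of the set of nonconstant $k$-jets of maps. The first set is semianalytic by [ARS], and the second by part (b). ∎

**Proof of Theorem 1(c).** By coherence, we may choose the $\rho_i$ locally so that they generate the ideal of $M'$ at every point. The CR vector fields complexify to the fields $\partial/\partial t_j$ in the coordinates $(z,t)$. So finite nondegeneracy is condition (ii) of Proposition 9, and $\ell$-finite nondegeneracy is the same condition with $|\alpha|\le\ell$.

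As $H$ ranges over the finitely nondegenerate maps and $\xi$ over $\mathbb C^{N'}$, the germs
$$t\mapsto \xi\cdot\rho_{i,w}\bigl(H(0),\bar H(\bar\gamma(0,t))\bigr)$$
form a tame set. By Lemma 4, the nonzero ones have order at most some $\ell_0$. For each $H$ and each $\xi\neq0$, condition (ii) says that one of them is nonzero. Hence the vectors in (ii) with $|\alpha|\le\ell_0$ already span $\mathbb C^{N'}$.

This spanning condition is a finitely described condition on the $\ell_0$-jet, so semianalyticity follows from part (b). ∎

## 8. Complements

**Deformations.** Let $M'_\epsilon=\{\rho(w,\bar w,\epsilon)=0\}$ depend real-analytically on $\epsilon\in\mathbb R^m$. Apply Theorem 1 to the target $\{(w,\epsilon):\operatorname{Im}\epsilon=0,\ \rho=0\}$. A holomorphic function that is real on $M$ is constant along Segre chains, hence constant. It follows that the set of $(p,q,\epsilon)$ admitting a nonconstant map $(M,p)\to(M'_\epsilon,q)$ is semianalytic.

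**Minimality is needed in Theorems 1(b) and 2.** Let $M=\{\operatorname{Im}(we^{-i|z|^2})=0\}\subset\mathbb C^2$, which is minimal exactly where $w\ne0$. In coordinates $(Z,W,F,\epsilon)$ near $0\in\mathbb C^4$, define $M'$ by
$$\epsilon\in\mathbb R,\qquad a:=We^{-i\epsilon^2|Z|^2}\in\mathbb R,\qquad \operatorname{Im}(Fe^{-i|Z|^2})=\sum_{k\ge1}a^k\int_0^{|Z|^2}\cos\bigl((k\epsilon^2-1)\theta\bigr)\,d\theta.$$
For small $\epsilon>0$, consider maps with $H(0)=(0,0,0,\epsilon)$ whose first two components form a local biholomorphism. If $\epsilon^{-2}\notin\mathbb N$, one such map is
$$H(z,w)=\Bigl(z/\epsilon,\ w,\ \sum_{k\ge1}\frac{w^k}{k\epsilon^2-1},\ \epsilon\Bigr).$$

If $\epsilon^{-2}=k\in\mathbb N$, there is none. Its last component would be constant, and its third would be a holomorphic function of $(Z,W)$. Averaging the last defining equation over $\arg Z$ and taking the coefficient of $a^k$ would make $|Z|^2$ constant.

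The admissible values of $\epsilon$ thus have infinitely many connected components near $0$. So Theorem 1(b), and with it Theorem 2, fails for this source. I do not know whether Theorem 1(a) holds at nonminimal points.
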